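\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\renewcommand{\bold}[1]{\smallskip\noindent{\bf\boldmath #1 }\nopagebreak[4]}
\newcommand{\qed}{\nopagebreak[4]\hfill\rule{2mm}{2.5mm}\bigskip}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gbar}{\overline{\Gamma}}
\newcommand{\Yt}{\widetilde{Y}}
\newcommand{\del}{\partial}
\newcommand{\zed}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Automorphic words and isomorphic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Whitehead's problem asks, given $n$ and two words in the free group $F_n$,
whether some automorphism of $F_n$ carries one word to the other.

In this paper we show that this problem is polynomial--time equivalent to
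graph isomorphism. In particular it can be solved in quasipolynomial time,
uniformly in the rank, and it is not NP--complete unless the polynomial
hierarchy collapses. The proof attaches to each word a finite graph, its
motif, which is a complete invariant of its orbit.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

An automorphic orbit in a free group has no preferred shortest word.
This is the main difficulty in {\em Whitehead's problem}: given $n$ and
$u,w\in F_n$, decide if $u$ and $w$ are {\em equivalent}, meaning that
$\phi(u)=w$ for some $\phi\in\Aut(F_n)$.

Whitehead's algorithm \cite{Wh} shortens both words as far as possible, and
then searches through the shortest words in the orbit. Roig, Ventura and
Weil \cite{RVW} showed that the first stage can be done in time polynomial in
\[
 N=n+|u|+|w|.
\]
The second stage can take exponential time, and the complexity of the
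problem itself has remained open. Our main result locates it exactly.
Throughout, the rank is part of the input.

\begin{theorem}
\label{thm:main}
Whitehead's problem is equivalent to the graph isomorphism problem, under
polynomial--time many--one reductions.
\end{theorem}

Graph isomorphism can be decided in quasipolynomial time \cite{Ba}, and it
lies in $\mathrm{NP}\cap\mathrm{coAM}$, a class with no NP--complete member
unless the polynomial hierarchy collapses (see \cite{KST}). Thus we have:

\begin{cor}
Whitehead's problem can be solved in time $\exp((\log N)^{O(1)})$.
It lies in $\mathrm{NP}\cap\mathrm{coAM}$, and it lies in $\mathrm{P}$ if and
only if graph isomorphism does.
\end{cor}

Theorem \ref{thm:main} is the union of the following two statements.

\begin{theorem}[Words as graphs]
\label{thm:upper}
To each $n$ and $w\in F_n$ one can assign, in polynomial time, a finite graph
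$M(w)$, so that $u$ and $w$ are equivalent if and only if $M(u)\cong M(w)$.
The same holds for tuples of words, and for ordered or unordered lists of
conjugacy classes.
\end{theorem}

\begin{theorem}[Graphs as words]
\label{thm:lower}
To each simple graph $\Lambda$ with $m\ge3$ vertices one can assign an
explicit word $w(\Lambda)$, of length and rank $O(m^2)$, so that two graphs
with the same numbers of vertices and edges are isomorphic if and only if
their words are equivalent.
\end{theorem}

\bold{Question.}
Does Whitehead's problem for finitely generated subgroups, solved in
\cite{Ge}, also reduce to graph isomorphism?

\bold{Decorations.}
Part of the proof resembles the work of Chas, McMullen and Phillips on
almost simple geodesics \cite{CMP}. They expand and contract the runs in a
word, and show that very few of these surgeries preserve its defect: at most
one run of each type can be contracted in this way. The resulting
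{\em decorations} form one--parameter families, and when these are normalized
a unique {\em motif} remains. We borrow these terms for automorphic orbits,
with length in place of defect. (The theorems of \cite{CMP} are not used.)

To see decorations in this setting, consider the words
\[
 y_1x^{k_1}y_1x^{-k_2}\;y_2x^{k_3}y_2x^{-k_4}\cdots
 y_{n-1}x^{k_{2n-3}}y_{n-1}x^{-k_{2n-2}},\qquad k_i\ge0,
\]
of a fixed length $L\ge2n$. The automorphisms $y_i\mapsto y_ix$ and
$y_i\mapsto xy_i$ expand one run and contract another. Thus these
$\binom{L-1}{2n-3}$ words lie in a single orbit, and they are shortest in it.
Geometrically, one end of the edge $y_i$ slides along the edge $x$.

In general an end can slide along a path that is not periodic. But we will
show that it never has three directions in which to slide for free. So its
positions again form a one--parameter family. When this family is a finite
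segment we choose its midpoint, and when it is periodic we record only a
cohomology class.

\bold{Motifs.}
To decide which edges are to slide, we open up the vertex of the rose and
look for the edges that $w$ crosses least often. These are {\em minimum cuts}
in the boundary of $F_n$. If some minimum cut crosses no other, we obtain a
canonical splitting of $F_n$. If not, the minimum cuts are the arcs on a
canonical surface. In either case we cut, normalize the decorations, and
continue in smaller rank. The motif $M(w)$ is the record of this process.

The surfaces also explain Theorem \ref{thm:lower}. The boundary components of
a surface can be permuted at will, so a single word can carry an
{\em unordered} list, such as the edges of a graph.

\bold{Outline of the paper.}
The induction runs over {\em diagrams}, defined in \S\ref{sec:background}.
Surgery on diagrams is studied in \S\ref{sec:surgery}, and decorations are
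normalized in \S\ref{sec:dec}. The dichotomy for minimum cuts is proved in
\S\ref{sec:cuts}, and the surfaces are shown to be canonical in
\S\ref{sec:surf}. Theorems \ref{thm:upper} and \ref{thm:lower} follow in
\S\ref{sec:motifs} and \S\ref{sec:hard}. The Appendix shows how to find the
minimum cuts in polynomial time.

\bold{Notes and references.}
In rank two, Whitehead's algorithm runs in polynomial time \cite{MS},
\cite{Kh}. Lee \cite{Le} bounds the number of shortest cyclic words in an
orbit by $O_n(L^{2n-3})$ when the generators occur with distinct frequencies,
and shows that this exponent is sharp. For generic inputs see \cite{KSS} and
\cite{Ka}; the general bound recorded in the latter is exponential.

The use of network flows to shorten words is due to \cite{RVW}.
Our treatment of cuts adapts three ideas from finite graphs: the Gomory--Hu
tree \cite{GH}, the circular structure of crossing minimum cuts \cite{DKL},
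and the observation of Dinitz and Vainshtein \cite{DV} that a non--terminal
vertex is spread along a path of minimum cuts. For cuts separating the ends of
a graph, see \cite{Du} and \cite{EP}. Whitehead graphs over subtrees appear in
\cite{CM}, and our surfaces are akin to those in the relative JSJ
decomposition of \cite{Ca}.

\section{Background and notation}
\label{sec:background}

In this section we define diagrams, and the cuts used to measure them.

\bold{Diagrams.}
Let $K$ be a free group of finite rank $n\ge0$. A {\em diagram} over $K$ is a
graph $\Gamma$ with a free action of $K$ and finite quotient $\Gbar$. Graphs
may be disconnected, and may have loops and multiple edges.

A {\em presentation} of $\Gamma$ is a finite connected graph $G$ with
$\pi_1(G)\cong K$, together with a map $\Gbar\to G$ sending edges to reduced
(possibly constant) edge paths, such that $\Gamma$ is the pullback of the
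universal cover of $G$. When $G$ is a rose, this is a labeling of the edges of
$\Gbar$ by words. The {\em length} of a presentation is the total length of
these paths. Its {\em size} is its length plus the number of cells of $\Gbar$
and $G$. All polynomial bounds are in terms of size, with absolute constants.

An isomorphism $\alpha:\Gbar_1\to\Gbar_2$ is {\em realized} if it lifts to an
isomorphism $\Gamma_1\to\Gamma_2$, equivariant for some isomorphism
$\phi:K_1\to K_2$. Equivalently, $\alpha$ commutes up to homotopy with a
homotopy equivalence $G_1\to G_2$; or again, $\alpha$ extends to a homotopy
equivalence between the mapping cylinders of the presentations.
For example, two words are equivalent if and only if the identity map between
the oriented loops they label is realized.

The stabilizer of a component of $\Gamma$ is finitely generated. We call the
component {\em finite}, {\em cyclic} or {\em nonabelian} according as its
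stabilizer has rank $0$, $1$ or more.

\bold{Cuts.}
The space of ends $\del K$ compactifies the vertex set $V$ of $\Gamma$.
A set $U\subset V$ has {\em trace} $A\subset\del K$ if $U\cup A$ is open and
closed in $V\cup\del K$. We only consider sets that have a trace. Two sets
with the same trace differ in finitely many vertices, and the number $d(U)$
of edges leaving $U$ is finite. Define the {\em weight} of a clopen set by
\[
 c(A)=\min\{d(U) : U\text{ has trace }A\},
\]
and call $U$ {\em optimal} if it attains this minimum. Optimality can be
checked one component at a time. A cyclic component has two ends. It
contributes a fixed positive integer to $c(A)$ if $A$ separates them, and zero
otherwise.

A {\em cut} is a nonempty, proper clopen subset of $\del K$. Let
$\kappa(\xi,\eta)$ be the least weight of a cut separating two distinct ends
$\xi$ and $\eta$, and let
\[
 \lambda=\min\kappa(\xi,\eta)\quad\text{and}\quad\mu=\max\kappa(\xi,\eta).
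\]
(We set $\mu=0$ in rank zero.) The invariant $\mu$ is at most the length of
any presentation.

\bold{Two inequalities.}
The function $d$ is submodular:
\begin{equation}
\label{eq:sub}
 d(U\cap U')+d(U\cup U')\le d(U)+d(U').
\end{equation}
We will mostly use this in the form
\begin{equation}
\label{eq:absorb}
 d(U\cap U')\ge d(U')\implies d(U\cup U')\le d(U).
\end{equation}
The hypothesis holds, for example, if $U'$ is optimal and its trace lies in
that of $U$. Applied to the complement of $U$, the same rule lets us remove
$U'$. We also have
\begin{equation}
\label{eq:three}
 d(U_1\cap U_2\cap U_3)+\sum_{i=1}^3 d\Big(U_i-\bigcup_{j\ne i}U_j\Big)
 \le\sum_{i=1}^3d(U_i).
\end{equation}
Indeed, the four sets on the left partition the vertices that lie in an odd
number of the $U_i$. So an edge counted $t\le1$ times on the right is counted
$t$ times on the left, and no edge is counted more than twice on the left.

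\bold{Splittings.}
A {\em splitting} is a minimal simplicial $K$--tree $S$, not a point, with
trivial edge stabilizers. If the action is free we call it a {\em free tree}.
Every splitting is obtained from a free tree $T$ by collapsing an invariant
set of edges. We present $S$ by a presentation $\Gbar\to T/K$ together with the
list of collapsed edges.

Deleting an open edge of $S$ leaves two {\em half--trees}. Each half--tree $Z$
determines a cut $\del Z$, and $c(\del Z)$ is the weight of the edge.
The {\em branches} at a vertex $v$ are the cuts $\del Z$ for the half--trees
hanging from $v$. The stabilizer $K_v$ permutes them freely, and together
with $\del K_v$ they partition $\del K$. The ranks $n_v$ of the stabilizers
satisfy $n_v<n$ and $\sum_{v\in S/K}n_v\le n$. If $S$ has no vertex of valence
two, then $S/K$ has at most $3n-3$ edges, and $S$ is determined by the set of
cuts $\del Z$, ordered by inclusion.

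A {\em placement} is an equivariant map $p$ from $V$ to the vertices of $S$;
edges are sent to geodesics. The set $p^{-1}(Z)$ has trace $\del Z$, and
$d(p^{-1}(Z))$ is the number of times $\Gbar$ passes over the corresponding
edge of $S/K$. We say $p$ is {\em tight} if every $p^{-1}(Z)$ is optimal.

\section{Surgery}
\label{sec:surgery}

In this section we show that a presentation which cannot be shortened by
local surgery also displays the cheapest cuts in $\del K$.

\begin{theorem}
\label{thm:tight}
Every splitting admits a tight placement, and one can be found in polynomial
time.
\end{theorem}

\begin{theorem}
\label{thm:min}
Given a diagram of rank $n\ge1$, one can find in polynomial time:
\begin{enumerate}
\item[(a)] a presentation over a rose of length at most $n\mu$; and
\item[(b)] a free tree in which $\kappa(\xi,\eta)$ is the least weight of an
edge on the line from $\xi$ to $\eta$, for all $\xi\ne\eta$.
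\end{enumerate}
\end{theorem}

\bold{Windows.}
Let $p$ be a placement in a free tree $T$, and let $T_0$ be a finite subtree.
We say $U$ is {\em supported} on $T_0$ if it contains or misses $p^{-1}(Z)$
for each half--tree $Z$ hanging from $T_0$. Every $U$ is supported on some
$T_0$. Contracting each of these sets $p^{-1}(Z)$ to a vertex and discarding
loops, we obtain a finite graph $W(T_0)$, of size polynomial in that of $T_0$
and the presentation. The sets supported on $T_0$ are the sets of vertices of
$W(T_0)$. So we can minimize $d$ among them in polynomial time by a maximum
flow computation, even if some vertices are required to lie in or out of $U$.

\begin{lemma}
\label{lem:window}
Suppose $p$ is tight, and the trace of $U$ contains or misses $\del Z$ for
each $Z$ hanging from $T_0$. Then $U$ can be changed outside $p^{-1}(T_0)$
into a set supported on $T_0$, without changing its trace or increasing $d(U)$.
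\end{lemma}

\bold{Proof.}
Add or remove each optimal set $p^{-1}(Z)$, using (\ref{eq:absorb}).
\qed

\bold{Slides.}
Let $Z$ hang from a vertex $v$ of $T$ along the edge $e$, and let
$X\subset p^{-1}(v)$. To {\em slide} $X$ is to move $gX$ across $ge$ for all
$g\in K$. This replaces $p^{-1}(Z)$ by $p^{-1}(Z)\cup X$, and has no effect on
the sets defined by other orbits of edges.

\bold{Proof of Theorem \ref{thm:tight}.}
Tightness is preserved by collapsing edges, so we may work in a free tree $T$.
Perform slides that reduce the length until none remain. Each is found by a
flow computation in some $W(v)$. We claim the final placement $p$ is tight.

Let $Z_0$ hang from $v$, and let $U$ have trace $\del Z_0$ and be supported
on $T_0\ni v$. Suppose $h\ne v$ is a leaf of $T_0$, and let $Z\ni h$ be the
half--tree cut off by the edge of $T_0$ at $h$. Then $Z$ lies in $Z_0$ or
misses it. In the first case $U\cap p^{-1}(Z)$ is obtained from $p^{-1}(Z)$ by
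sliding some vertices out of $h$, so it has at least as many boundary edges.
By (\ref{eq:absorb}) we can add $p^{-1}(Z)$ to $U$ without increasing $d(U)$.
In the second case we can likewise remove it. This prunes $h$ from $T_0$.
When only $v$ remains, $U$ itself is obtained from $p^{-1}(Z_0)$ by a slide,
and so $d(U)\ge d(p^{-1}(Z_0))$.
\qed

\bold{Whitehead moves.}
Now let $T$ be the Cayley tree of a basis, and let $\cA$ be the set of
generators and their inverses. The {\em Whitehead graph} $W=W(1)$ has a vertex
for each letter $a\in\cA$ and for each vertex of $\Gbar$. The degree of $a$ is
the number of occurrences of $a^{\pm1}$. Let $\kappa_W(a,b)$ be the minimum of
$d(D)$ over sets $D$ of vertices of $W$ containing $a$ and not $b$.

Suppose $D$ contains $a$ and not $a^{-1}$. Stretch the vertex of the rose
into an edge separating $D$ from its complement, and then collapse the edge
$a$. This gives a new presentation over a rose, whose length has changed by
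$d(D)-\deg(a)$. As in \cite{RVW}, we repeat such moves while they reduce the
length. In polynomial time we reach a {\em minimal} presentation, meaning one
with
\begin{equation}
\label{eq:minimal}
 \kappa_W(a,a^{-1})=\deg(a)\quad\text{for all }a\in\cA.
\end{equation}

\bold{Proof of Theorem \ref{thm:min}.}
Take a minimal presentation. We first show that for distinct letters,
\begin{equation}
\label{eq:local}
 \kappa(a^\infty,b^\infty)=\kappa_W(a,b).
\end{equation}
The inequality $\le$ is clear. For the converse, let $U$ be supported on
$T_0\ni1$. Let $h\ne1$ be a leaf of $T_0$, with last letter $x$, and define
$Z\ni h$ as above. Passing to the complement if necessary, we may assume the
trace of $U$ contains $hx^\infty$. Then $U\cap p^{-1}(Z)$ is a set of vertices
of $W(h)$ containing $x$ and not $x^{-1}$. By (\ref{eq:minimal}) and
(\ref{eq:absorb}), we can add $p^{-1}(Z)$ to $U$ without increasing $d(U)$.
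No end $a^\infty$ changes sides, since $a^\infty\in\del Z$ implies
$a^\infty=hx^\infty$. Pruning $T_0$ down to $\{1\}$ proves (\ref{eq:local}).
In particular $\deg(a)\le\mu$, which is (a).

The Gomory--Hu theorem \cite{GH}, \cite[\S15.4]{Sc} provides, in polynomial
time, a tree $\Theta$ with vertex set $\cA$ and a retraction $\rho$ from the
vertices of $W$ to $\cA$, such that for each edge $ab$ of $\Theta$ the preimage
of either side attains $\kappa_W(a,b)$. Replace the vertex of the rose by
$\Theta$, and place the vertices of $\Gbar$ using $\rho$. Let $T'$ be the
universal cover. By (\ref{eq:local}), its edges have weights $\deg(a)$ and
$\kappa_W(a,b)$.

Consider a line from $\xi$ to $\eta$ in $T'$ whose least weight is $m$.
It passes through the copies of $\Theta$ at $g_i\in K$, $i\in\zed$, where
$g_{i+1}=g_ia_{i+1}$. Suppose $c(A)<m$. By (\ref{eq:local}), $A$ cannot
separate $g_ia_i^{\infty}$ from $g_ia_i^{-\infty}$. Following the path in
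$\Theta$, we see that it cannot separate $g_ia_i^{-\infty}$ from
$g_ia_{i+1}^\infty=g_{i+1}a_{i+1}^\infty$ either. These ends converge to $\xi$
and $\eta$, so $A$ does not separate $\xi$ from $\eta$. This proves (b).
\qed

The proof also shows that in a minimal presentation,
\begin{equation}
\label{eq:lambda}
 \lambda=\min_{a\ne b}\kappa_W(a,b).
\end{equation}

\section{Decorations}
\label{sec:dec}

Tight placements are not unique. In this section we show that each vertex of a
nonabelian component has at most one degree of freedom, and that all of these
can be fixed at once, without making choices.

Let us say a vertex $x\in V$ {\em reaches} a half--tree $Z$ if some optimal set
with trace $\del Z$ contains $x$.

\begin{theorem}
\label{thm:segment}
Let $S$ be a splitting, and let $x$ lie in a nonabelian component of $\Gamma$.
There is a unique finite edge path $I_x\subset S$, embedded and possibly a
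single vertex, such that $x$ reaches exactly the half--trees that meet $I_x$.
It can be found in polynomial time.
\end{theorem}

We give edges length one, and call the midpoint of $I_x$ the {\em center} of $x$.

\begin{theorem}
\label{thm:center}
Sending each vertex to its center gives a tight placement of the nonabelian
components of $\Gamma$ in the barycentric subdivision of $S$.
\end{theorem}

\bold{Proof of Theorem \ref{thm:segment}.}
A finite subtree is determined by the half--trees it meets. So it suffices to
construct $I_x$ in a free tree $T$, and project it to $S$.

Consider the vertices $p(x)$, as $p$ ranges over tight placements in $T$.
If $p(x)\in Z$ then $x$ reaches $Z$. Conversely, suppose $U\ni x$ is optimal
with trace $\del Z$, and $v=p(x)\notin Z$. Let $Z_1\supset Z$ hang from $v$.
By (\ref{eq:absorb}), $U\cup p^{-1}(Z_1)$ is optimal. By Lemma
\ref{lem:window}, so is $p^{-1}(Z_1)\cup X$ for some $X$ with
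$x\in X\subset p^{-1}(v)$. Sliding $X$ gives a tight placement with $x$ one step
closer to $Z$, and we can continue until $x$ enters $Z$. Thus the positions
$p(x)$ are the vertices of a subtree $I_x$, which meets exactly the half--trees
that $x$ reaches.

Suppose $x$ reaches three disjoint half--trees, by optimal sets $U_1,U_2,U_3$.
Then $U_i-\bigcup_{j\ne i}U_j$ has the same trace as $U_i$, so
(\ref{eq:three}) gives $d(U_1\cap U_2\cap U_3)=0$. But this intersection is
finite and contains $x$, whose component is infinite. So $I_x$ does not branch.

All tight placements have the same length $\ell$. The stabilizer of the
component of $x$ is generated by elements $h$ such that $x$ is joined to $hx$
by a path using each orbit of edges at most twice. Two of these, $h_1$ and
$h_2$, do not commute. Each moves every vertex of $I_x$ by at most $2\ell$, so
$I_x$ lies within distance $\ell$ of both axes. The axes overlap in length at
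most $4\ell$, since otherwise a commutator of $h_1^{\pm1}$ and $h_2^{\pm1}$
would fix a point. Hence $I_x$ has length $O(\ell)$. It can be traced out from
$p(x)$, one slide at a time.
\qed

\bold{Proof of Theorem \ref{thm:center}.}
We may discard the other components. Let $Z$ be a half--tree cut off by an
edge $e$, and let $z$ be an interior point of $e$ other than its midpoint.
Let $U_z$ be the set of vertices whose centers lie on the same side of $z$ as
$Z$. It has trace $\del Z$, and we must show it is optimal.

The optimal sets with trace $\del Z$ are closed under union and intersection,
by (\ref{eq:sub}), and each differs from $U_z$ in finitely many vertices. So it
suffices to find, for any $x\in U_z$ and $y\notin U_z$, one that contains $x$
and not $y$. Indeed, $U_z$ is then a finite union of finite intersections of
such sets.

Since $I_x$ meets $Z$, one of these optimal sets contains $x$. Similarly one of
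them, say $U$, omits $y$. If $I_x\subset Z$ then all of them contain $x$, and if
$I_y$ misses $Z$ then all of them omit $y$. In either case we are done.

Otherwise both segments contain $e$. Using signed distance from $z$, positive
on $Z$, write $I_x=[a_x,b_x]$ and $I_y=[a_y,b_y]$. Then
\[
 a_x+b_x>0>a_y+b_y,
\]
so $b_x>b_y$ or $a_y<a_x$. The two cases are exchanged by taking complements.
In the first, $x$ reaches a half--tree $Z'\subset Z$ that $y$ does not reach.
Let $U'\ni x$ be optimal with trace $\del Z'$. Then $U\cup U'$ is optimal by
(\ref{eq:absorb}), and it contains $x$ and not $y$.
\qed

\section{Minimum cuts}
\label{sec:cuts}

In this section we assume $n\ge2$ and $\lambda>0$, and describe the
{\em minimum cuts}, those of weight $\lambda$.

Two cuts {\em cross} if they divide $\del K$ into four nonempty sets.
A minimum cut is {\em isolated} if it crosses no other minimum cut.

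\bold{Surface models.}
Let $\Sigma$ be a compact surface, possibly disconnected or nonorientable.
Form a connected space $Y$ by gluing some of its boundary circles, called
{\em inner}, to essential loops in disjoint finite graphs $G_v$. The other
circles are {\em outer}. We require each component of $\Sigma$ to have negative
Euler characteristic and at least one outer circle.

The universal cover $\Yt$ is made of trees covering the $G_v$ and {\em sheets}
covering the components of $\Sigma$. Each sheet is bounded by inner and outer
lines. By an {\em arc} we mean a properly embedded arc in a sheet, joining two
different outer lines. An arc separates $\Yt$, and so defines a complementary
pair of cuts. We say $Y$ is a {\em surface model} for $\Gamma$ if $\pi_1(Y)=K$
and the minimum cuts are exactly those defined by arcs.

\begin{theorem}
\label{thm:dich}
Either the isolated minimum cuts are the cuts $\del Z$ of a splitting $S_0$
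with no vertex of valence two, or there are no isolated minimum cuts and
$\Gamma$ has a surface model.
\end{theorem}

The proof rests on two facts, which follow from (\ref{eq:sub}) and
(\ref{eq:three}) applied to optimal sets.
\begin{enumerate}
\item[(M1)] If $A$ and $B$ are minimum cuts, $A\cap B\ne\emptyset$ and
$A\cup B\ne\del K$, then $A\cap B$ and $A\cup B$ are minimum cuts.
\item[(M2)] There are no disjoint nonempty sets $P,P_1,P_2,P_3$ such that each
$P\cup P_i$ is a minimum cut.
\end{enumerate}

\bold{Cutting a diagram.}
A splitting $S$ is {\em narrow} if all its edges have weight $\lambda$.
Let $q$ be a tight placement in such an $S$, and let $v$ be a vertex. For each
half--tree $Z$ hanging from $v$, contract $q^{-1}(Z)$ to a single vertex, and
discard the edges inside it. The result is a diagram $\Gamma_v$ over $K_v$.
We call the new vertices {\em terminals}, and identify them with the branches
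at $v$. Taken together, the graphs $\Gbar_v$, $v\in S/K$, have $\lambda+2$ more
cells than $\Gbar$ for each edge of $S/K$.

To present $\Gamma_v$, lift $q$ to a free tree $T$ collapsing to $S$, and use
the preimage of $v$, with each terminal placed at the foot of its edge.
Conversely, any presentations $\Gbar_v\to G_v$ can be {\em reassembled} into a
presentation of $\Gamma$ and $S$: join the graphs $G_v$ by the edges of $S/K$,
attached at the images of the terminals.

\begin{lemma}
\label{lem:cut}
We have $\mu(\Gamma_v)\le\mu(\Gamma)$. A finite, nonempty, proper set of
branches at $v$ forms a minimum cut if and only if it is the set of terminals in
a finite set $U$ of vertices of $\Gamma_v$ with $d(U)=\lambda$.
\end{lemma}

\bold{Proof.}
Let $U\subset V$ be optimal, with trace $A$. It is supported on a finite subtree
of $T$, so it contains or misses all but finitely many of the sets $q^{-1}(Z)$.
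Each of these has $d=\lambda$. By (\ref{eq:absorb}), we can add $q^{-1}(Z)$ to
$U$ if $\del Z$ meets $A$, and remove it otherwise, without increasing $d(U)$.
The result descends to a set in $\Gamma_v$ with trace $A\cap\del K_v$, whose
terminals are the branches that meet $A$. This gives the inequality and one
implication. For the other, take the preimage of $U$ in $V$.
\qed

\bold{Bunches and rows.}
A narrow splitting is {\em full} if it has no vertex of valence two, and no
minimum cut separates two points of any $\del K_v$. To obtain one, take the tree
of Theorem \ref{thm:min}(b), collapse the edges of weight greater than
$\lambda$, and erase the vertices of valence two.

A {\em bunch} at $v$ is a finite set of branches, including at least two and
omitting at least two, whose union is a minimum cut. It is {\em simple} if its
members lie in distinct $K_v$--orbits. Given a simple bunch, we can pull its
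edges off $v$ onto a new vertex, joined to $v$ by a new edge. Doing so
equivariantly gives a full splitting with one more orbit of edges. After at most
$3n-3$ steps we reach a full splitting with no simple bunch. Fix such a
splitting $S$ for the rest of this section.

\begin{lemma}
\label{lem:rows}
If $K_v$ is trivial there are no bunches at $v$. Otherwise the bunches are the
finite intervals, with two or more members, in a family of disjoint {\em rows}
$(k^jP)_{j\in\zed}$, where $P$ is a branch and $1\ne k\in K_v$. Each row is the
set of terminals of a component of $\Gamma_v$ with stabilizer $\langle k\rangle$.
\end{lemma}

\bold{Proof.}
The first statement is clear. A minimal bunch $D$ is not simple, so it meets a
translate $D'\ne D$. By (M1) and minimality, $D\cap D'$ and $D-D'$ are single
branches. Thus $D=\{P,kP\}$, and by (M1) every finite interval in $(k^jP)$ forms
a minimum cut. Now let $D$ be any bunch meeting this row, and let $J$ be a
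maximal interval of the row contained in $D$. Then $D=J$; otherwise $J$, its two
neighbors and $D-J$ would violate (M2). Since every bunch contains a minimal
one, this proves the second statement.

Choose $U$ for $\{P,kP\}$ by Lemma \ref{lem:cut}. A finite set containing a
terminal has $d\ge\lambda$, so we may take $U$ connected. By (\ref{eq:absorb}),
$d(U\cup kU\cup\dots\cup k^jU)\le\lambda$ for all $j$. Hence no edge leaves
$\bigcup_{j\in\zed}k^jU$, since it would have infinitely many translates that
also do. This union is the required component.
\qed

\begin{lemma}
\label{lem:nested}
A minimum cut that crosses no edge of $S$ is, up to complement, a branch or the
union of a bunch.
\end{lemma}

\bold{Proof.}
Suppose $A$ is not a branch. Then each edge has exactly one side that meets both
$A$ and its complement. Orient the edge toward that side. The cuts along a ray
shrink to a point of $\del K$, so by following the arrows we arrive at a vertex
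$v$ where $A$ contains or misses every branch. Since $S$ is full, $A$ or its
complement misses $\del K_v$, and by compactness it is a finite union of
branches.
\qed

A branch at a trivalent vertex, or in a row, has two {\em neighbors}: the other
two branches, or the adjacent members of the row. Its union with either neighbor
is a minimum cut.

\begin{lemma}
\label{lem:band}
An edge $e=[v,v']$ is crossed by a minimum cut if and only if it has neighbors
$P,P_*$ at $v$ and $P',P'_*$ at $v'$, such that $P\cup P'$ and $P_*\cup P'_*$
are minimum cuts.
\end{lemma}

\bold{Proof.}
Such a cut $P\cup P'$ crosses $e$. Conversely, let $A$ be a minimum cut crossing
$e$. It crosses finitely many edges. Suppose it crosses another one, whose side
facing away from $e$ is $B'$. Then $A\cup B'$ and $A-B'$ are minimum cuts
crossing fewer edges. One of them still crosses $e$, because $B'$ is a proper
subset of a side of $e$. So we may assume $A$ crosses only $e$.

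Let $B$ be the branch at $v$ through $e$. Then $A\cup B$ and $A-B$ are minimum
cuts and unions of branches at $v$, possibly together with $\del K_v$. The same
holds for the complement $A^c$. If $K_v$ is trivial, $A-B$ and $A^c-B$ must be
single branches. Otherwise, say $A$ misses $\del K_v$. Then by Lemma
\ref{lem:rows}, $A\cup B$ is an interval in a row, with $B$ at one end. In either
case $B$ has one neighbor $P\subset A$ and one neighbor $P_*\subset A^c$. The
same is true at $v'$, and
\[
 P\cup P'=A\cap(B\cup P)\cap(B^c\cup P')
\]
is a minimum cut by (M1). Replacing $A$ by $A^c$ gives $P_*\cup P'_*$.
\qed

\bold{Proof of Theorem \ref{thm:dich}.}
Every bunch crosses its shift along its row. So by Lemma \ref{lem:nested}, the
isolated cuts are the sides of the edges of $S$ that no minimum cut crosses.
If there are any, we obtain $S_0$ by collapsing the other edges.

Now suppose every edge is crossed. By Lemma \ref{lem:band}, the vertices with
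trivial stabilizer are trivalent, and at the other vertices every branch is in a
row. We build $\Yt$ equivariantly, as follows. Replace each trivalent vertex by a
disk. Replace each other vertex by a Cayley tree for $K_v$, and for each row
$(k^jP)$ glue the bottom of an infinite strip along the axis of $k$. Replace each
edge by a band, attached to the disks and to the tops of the strips in the order
of the rows. Attach it so that one side of the band runs between $P$ and $P'$,
and the other between $P_*$ and $P'_*$.

The space $\Yt$ is simply connected, and $K$ acts on it freely and cocompactly.
The disks, strips and bands descend to a surface $\Sigma$. A component made of
$t$ disks and $a$ annuli has $(3t+a)/2$ bands, so its Euler characteristic is
$-(t+a)/2<0$. The sides of the bands lie on outer circles.

{\em Arcs give minimum cuts.}
Let $\Pi$ be a connected union of finitely many disks and strips, with the bands
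that join them. In each strip select a finite interval of its row, of three or
more members, with the bands of $\Pi$ in its interior. This gives a partition of
$\del K$. Its parts are the branches leaving $\Pi$ from a disk or a selected
interval, and one {\em remainder} for each strip, the complement of its selected
interval. The parts are cyclically ordered around $\Pi$, with an outer line
between each one and the next.

We claim any two consecutive parts form a minimum cut. This is clear for a single
disk or strip. Suppose we attach one more, with partition
$(B^c,P'_1,\dots,P'_s)$, to a piece with partition $(B,P_1,\dots,P_r)$, so that
$P_1$ becomes adjacent to $P'_1$. In the notation of Lemma \ref{lem:band} we have
$P_1\subset P$, $P_r\subset P_*$ and $P'_1=P'$. Thus
\[
 P_1\cup P'_1=(P\cup P')\cap(B\cup P_1)
\]
is a minimum cut by (M1), and so is $P_r\cup P'_s$. The claim follows. By (M1)
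again, every proper cyclic interval of parts is a minimum cut. These intervals
are cuts defined by arcs, and every arc occurs when $\Pi$ and its intervals are
large enough.

{\em Minimum cuts are given by arcs.}
This is clear for branches and bunches, so suppose the minimum cut $A$ crosses a
band. Choose $\Pi$ in the same sheet, containing all bands of that sheet crossed
by $A$. Then $A$ contains or misses each branch leaving $\Pi$. Take each selected
interval so long that its extreme members $P_1,P_2$ lie on the same side of $A$
as $\del K_v$, say outside $A$. If $A$ met the remainder $P$, then $A\cup P$
would be a minimum cut by (M1), and $P,P_1,P_2,A-P$ would violate (M2). Thus $A$
is a union of parts. Finally, $A$ is a cyclic interval, or else a maximal interval
$J\subset A$, its two neighbors and $A-J$ would violate (M2).
\qed

\section{Surfaces}
\label{sec:surf}

In this section we show that a diagram avoids the interior of its surface model,
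and that the model is canonical. We write $K_v$ for the stabilizers of the trees
in $\Yt$. An orientation of a boundary line is a choice of generator for its
stabilizer.

\begin{theorem}
\label{thm:avoid}
In a surface model, the stabilizer of an infinite component of $\Gamma$ either
lies in a unique $K_v$, or preserves a unique outer line, but not both.
\end{theorem}

\begin{theorem}
\label{thm:canon}
Let $\Gamma_1,\Gamma_2$ have surface models, and let the isomorphism
$\phi:K_1\to K_2$ match up their minimum cuts. Then $\phi$ induces equivariant
bijections between trees, between sheets, and between oriented inner and outer
lines, preserving incidence. Corresponding components of $\Sigma_1$ and
$\Sigma_2$ have the same Euler characteristic and orientability, and coherent
orientations of their boundaries correspond.
\end{theorem}

\bold{Two trees.}
The trees and sheets of $\Yt$ are the vertices of a bipartite tree $\cB$, with
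one edge for each inner line. We can also cut $\Sigma$ along disjoint arcs into
disks and collars of the inner circles. The dual tree $S$ is a narrow splitting
whose nontrivial vertex stabilizers are the $K_v$. A nontrivial element fixes at
most one vertex of $S$. If it preserves a sheet, then it fixes a vertex of $S$
exactly when it preserves an inner line of that sheet. Distinct inner lines of a
sheet lie at distinct vertices of $S$.

\bold{Tame elements.}
Let $g^\pm\in\del K$ be the fixed points of $g\ne1$. We say $g$ is {\em tame} if
there is a uniform bound on the number of translates of the pair $\{g^+,g^-\}$
separated by a minimum cut.

\begin{lemma}
\label{lem:tame}
An element is tame if and only if it lies in some $K_v$ or preserves an outer
line.
\end{lemma}

\bold{Proof.}
An arc separates no two points of $\del K_v$, and it separates the ends of just
two outer lines. So these elements are tame.

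Let $g$ be any other element. Give $\Sigma$ a hyperbolic metric with geodesic
boundary, so each sheet compactifies to a disk. If $g$ preserves a sheet $E$, its
axis is interior. Let $a,a'$ be its endpoints, and choose $h$ preserving $E$ whose
axis crosses that of $g$. If $g$ preserves no sheet, it has an axis in $\cB$,
which enters and leaves some sheet $E$ along distinct inner lines. Choose points
$a$ and $a'$ on these, and let $h$ generate the stabilizer of the first.

In both cases $\{h^+,h^-\}$ links $\{a,a'\}$ on the boundary of $E$, and no
nontrivial power of $h$ commutes with $g$. Let $o$ be an outer line of $E$. For
some $j_0$ and all $i,j\ge j_0$, the arc from $h^{-i}o$ to $h^jo$ separates $a$
from $a'$, and hence $g^+$ from $g^-$. So the arc from $h^{-j}o$ to $h^jo$
separates all the distinct pairs $h^i\{g^+,g^-\}$ with $|i|\le j-j_0$, and $g$ is
not tame.
\qed

\bold{Proof of Theorem \ref{thm:avoid}.}
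Let $H$ be the stabilizer and $1\ne g\in H$. Choose a path $\sigma$ in $\Gamma$,
with $r$ edges, from a vertex $x$ to $gx$. If the trace of $U$ separates $kg^+$
from $kg^-$, then some $kg^j\sigma$ contains an edge leaving $U$. Each edge lies
in $k'\sigma$ for at most $r$ elements $k'\in K$. So a minimum cut separates at
most $r\lambda$ pairs, and $g$ is tame.

By Lemma \ref{lem:tame}, every element of $H$ fixes a vertex of $\cB$. Since $H$
is finitely generated, $H$ fixes a vertex \cite[I.6.5]{Se}. If this vertex is a
sheet, then every axis of $H$ is a boundary line. A nonabelian group would have
crossing axes, so $H$ is cyclic and preserves a boundary line. Finally, a
nontrivial element that preserves an outer line preserves no other boundary line
of its sheet. So it fixes no other vertex of $\cB$, and uniqueness follows.
\qed

\bold{Proof of Theorem \ref{thm:canon}.}
We recover each object from $K$ and its minimum cuts. The sets $\del K_v$ are the
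maximal sets of two or more ends separated by no minimum cut, as one sees from
$S$. Arcs in different sheets are disjoint, so their cuts do not cross. Any two
arcs in the same sheet both cross a third, since its outer lines accumulate on all
of its limit set. Thus the sheets are the connected components of the crossing
relation.

Let $Q$ be the stabilizer of a sheet. By Lemma \ref{lem:tame}, its boundary lines
correspond to the maximal cyclic subgroups of $Q$ with tame generators. Such a
line is inner, and attached at $v$, exactly when its group lies in $K_v$. The Euler
characteristic is given by the rank of $Q$. Lastly, a choice of orientations for
all the boundary circles comes from an orientation of the surface exactly when
their sum vanishes in $H_1(Q,\zed)$.
\qed

\section{Motifs}
\label{sec:motifs}

In this section we construct the motif of a diagram, and deduce Theorem
\ref{thm:upper}.

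A {\em structure} is a finite set with a string, or label, attached to each
ordered pair of elements. Isomorphisms must preserve labels. Unary and binary
relations can be recorded in the labels. In particular, a graph is a structure on
its vertices and oriented edges.

\begin{theorem}
\label{thm:motif}
Given a diagram $\Gamma$, one can construct in polynomial time a structure
$M(\Gamma)\supset\Gbar$, so that an isomorphism $\Gbar_1\to\Gbar_2$ is realized if
and only if it extends to an isomorphism $M(\Gamma_1)\to M(\Gamma_2)$.
\end{theorem}

\bold{Records and children.}
To each diagram we will assign a list of diagrams, its {\em children}, and a
structure $R(\Gamma)$, its {\em record}. The record contains $\Gbar$ and disjoint
copies of the quotient graphs of the children. Each of these graphs comes with an
extra element, its {\em tag}, which is related to its cells and labeled by its
rank. The tag of $\Gamma$ is also related to the rest of the record, which notes
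which of the four cases below applies. In each case we will verify:
\begin{quote}
$(*)$ An isomorphism $\alpha:\Gbar_1\to\Gbar_2$ is realized if and only if it
extends to an isomorphism $R(\Gamma_1)\to R(\Gamma_2)$ whose restriction to each
child is realized.
\end{quote}
The division into cases is intrinsic, so we may assume $\Gamma_1$ and $\Gamma_2$
fall under the same case.

\bold{Windings.}
We will need to record the homotopy class of a map from a finite graph $C$ to a
circle. Each orientation $o$ of the circle gives a class in $H^1(C,\zed)$. This
class has a unique harmonic representative $\theta_o$, a rational function on
oriented edges that can be found by linear algebra. To {\em record the winding} of
$C$, we include the two orientations as a pair of elements, and label $(e,o)$ by
$\theta_o(e)$ in lowest terms.

\bold{I. Small rank.}
Suppose $n\le1$. There are no children. If $n=1$, then $G$ is homotopy equivalent
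to a circle, and we record the winding of $\Gbar$. Property $(*)$ is clear.

\bold{II. Free factors.}
Suppose $n\ge2$, and either $\lambda=0$ or $\Gamma$ has finite components. Mark the
finite components and set them aside. Their maps to $G$ are null--homotopic, so
they impose no further condition.

Take a minimal presentation of what remains. By (\ref{eq:minimal}), the letters of
positive degree in a component of $W$ are closed under inversion. When there are
any, they generate a free factor $K^j$, and each component of $\Gbar$ uses the
letters of just one $K^j$. The children are the resulting diagrams
$\Gamma^j\subset\Gamma$ over the $K^j$, and we record the inclusions
$\Gbar^j\subset\Gbar$. They have no finite components, and $\lambda(\Gamma^j)>0$ by
(\ref{eq:lambda}). Restricting vertex sets to $\Gamma^j$ shows that its function
$\kappa$ is at most that of $\Gamma$. In particular $\mu(\Gamma^j)\le\mu(\Gamma)$.

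A line in the Cayley tree that contains an unused letter, or passes from one factor
to another, is separated by a cut of weight zero. Thus the translates of the
$\del K^j$ are the maximal sets of two or more ends on which $\kappa>0$. A
realization of $\alpha$ must respect these sets, so it restricts to realizations
for the children. Conversely, realizations for the children extend over the free
product, since the total ranks agree. This proves $(*)$.

In the remaining two cases $n\ge2$, $\lambda>0$ and all components are infinite.

\bold{III. Isolated cuts.}
Suppose Theorem \ref{thm:dich} gives a splitting $S_0$.

First consider a cyclic component whose stabilizer $H$ has an axis in $S_0$. Let
$m$ be the least number of edges separating its two ends. Replace the component,
equivariantly, by a copy of this axis with each edge repeated $m$ times. The weight
function $c$ does not change. Up to homotopy, the old and new quotient components
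both map to $G$ through a circle with fundamental group $H$. Record both windings
around this circle. Let $\Gamma'$ be the diagram obtained by making all these
replacements.

Let $S$ be the barycentric subdivision of $S_0$. Define a placement $q$ of
$\Gamma'$ in $S$ as follows. Each new component is placed along its axis. Each other
cyclic component is placed at the unique vertex fixed by its stabilizer. The vertices
of the nonabelian components are placed at their centers in $S_0$. By Theorem
\ref{thm:center}, $q$ is tight.

The children are the diagrams $\Gamma'_v$, $v\in S/K$. We add $\Gbar'$ and $S/K$ to
the record, and note which cells of $\Gbar'$ are cells of $\Gbar$. We also note the
vertex $v$ of each child, and the origin of each of its cells. A vertex comes from a
vertex of $\Gbar'$ or an oriented edge of $S/K$. An oriented edge comes from an
oriented edge of $\Gbar'$ and a position along its image in $S/K$.

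A realization of $\alpha$ preserves weights and optimal sets. So it induces an
isomorphism of the trees $S_0$ that respects axes, multiplicities and centers. It
therefore induces an isomorphism of records, realized on each child.

Conversely, suppose we are given such an isomorphism of records. It extends to
homotopy equivalences between the mapping cylinders of the children. Join the
terminals of these cylinders in pairs by the edges of $S/K$. As in reassembly, this
gives a space homotopy equivalent to $G$. The map from $\Gbar'$ to this space runs
through the graphs $\Gbar'_v$ and the new edges, as specified by the record. The
homotopy equivalences therefore glue to one that realizes $\Gbar'_1\to\Gbar'_2$. Each
new component surjects onto the fundamental group of its circle, so the circles
correspond up to homotopy, with their recorded orientations. The recorded windings
now show that $\alpha$ is realized as well. This proves $(*)$.

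\bold{IV. Surfaces.}
Suppose Theorem \ref{thm:dich} gives a surface model. There is one child for each
graph $G_v$. It is the diagram over $K_v$ formed by the components whose stabilizers
lie in $K_v$, with one loop added to the quotient for each inner circle attached to
$G_v$.

We record the components of $\Sigma$, with their Euler characteristics and
orientability. We record the two orientations of each boundary circle, whether it is
inner, the component it bounds, and which orientations are coherent. We note which
cells of the children come from $\Gbar$, and which oriented loops come from which
oriented inner circles. By Theorem \ref{thm:avoid}, each remaining component of
$\Gbar$ maps through a unique outer circle, and we record its winding.

If $\alpha$ is realized, then Theorem \ref{thm:canon} gives the required isomorphism
of records. Conversely, by the classification of surfaces, an isomorphism of records
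gives a homeomorphism $\Sigma_1\to\Sigma_2$ with the prescribed action on oriented
boundary circles. (On a nonorientable surface, any one circle can be reversed.) Glue
it, along the inner circles, to the homotopy equivalences between the mapping
cylinders of the children. The result realizes $\alpha$, and $(*)$ follows.

\bold{Proof of Theorem \ref{thm:motif}.}
Let $M(\Gamma)$ be the union of the records of $\Gamma$ and all its descendants, with
each label marked by its generation. The rank drops in cases III and IV, and case II
never occurs twice in succession. So there are $O(n)$ generations, and the stated
property follows from $(*)$ by induction.

It remains to bound the running time. The ranks in each generation sum to at most
$n$, and each diagram has $O(n)$ children. So there are polynomially many descendants.

The main point is that $\mu$ never increases. We have checked this in case II, and in
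case III it is Lemma \ref{lem:cut}. In case IV, cut along the splitting $S$ of
\S\ref{sec:cuts}, with each component whose stabilizer lies in $K_v$ placed at $v$.
By Lemma \ref{lem:rows}, the child is obtained from $\Gamma_v$ by replacing the
component of each row by a line with the same stabilizer. This can only lower weights.

From parent to child, the quotient graph gains $O(n\mu)$ cells. By Theorem
\ref{thm:min}(a), we can give each child a presentation of length at most $n\mu$
before going on. Thus all descendants have size bounded by one polynomial in the size
of the input.

Finally, each step takes polynomial time. The stabilizers of components, and the
generators and axes of the cyclic ones, are read off from a spanning forest of
$\Gbar$. The splitting or surface model is provided by Theorem \ref{thm:alg} below,
the multiplicities $m$ by a tight placement, and the centers by Theorem
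\ref{thm:segment}. In case IV, a tight placement in $S$ is constant on exactly those
components whose stabilizers lie in some $K_v$. The others are matched with outer
circles by comparing cyclic words.
\qed

\bold{Proof of Theorem \ref{thm:upper}.}
Represent a word by a loop, a tuple by a bouquet of loops, and a list of conjugacy
classes by disjoint loops. In the motif, mark the positive orientation of each loop,
and number the loops if their order matters. Then apply Theorem \ref{thm:motif}. A
structure can be encoded as a simple graph, faithfully and in polynomial time, by
joining each ordered pair with a gadget that spells out its label.
\qed

\section{Graphs as words}
\label{sec:hard}

In this section we prove Theorem \ref{thm:lower}, and so complete the proof of
Theorem \ref{thm:main}.

\bold{The word of a graph.}
Let $\Lambda$ be a simple graph on $\{1,\dots,m\}$, $m\ge3$. Let $r_1,\dots,r_s$ be
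the following list of words in $F_m=\langle x_1,\dots,x_m\rangle$: each $x_i$; each
$x_ix_j$ with $i<j$; and a second copy of $x_ix_j$ for each edge $ij$ of $\Lambda$.
We define
\[
 w(\Lambda)=r_1\,(t_2r_2t_2^{-1})\cdots(t_sr_st_s^{-1})
 \in K=F_m*\langle t_2,\dots,t_s\rangle.
\]
Let $\Sigma$ be a disk with $s$ holes, and form $Y$ by gluing the coherently oriented
holes to a rose along the words $r_j$. Then $\pi_1(Y)=K$, and the outer circle
represents $w(\Lambda)$.

\begin{lemma}
\label{lem:model}
The space $Y$ is a surface model for $w(\Lambda)$.
\end{lemma}

\bold{Proof.}
The Whitehead graph of the cyclic words $x_i$ and $x_ix_j$, $i<j$, is the complete
bipartite graph $K_{m,m}$, up to subdivision. Its degree and edge connectivity are both
$m$, so (\ref{eq:minimal}) holds. By (\ref{eq:lambda}), a cut that divides some
$\del K_v$ separates the ends of at least $m\ge3$ inner lines attached at $v$.

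For the diagram of $w(\Lambda)$, the weight $c(A)$ of a cut is the number of outer
lines whose ends it separates. Going around the boundary of a sheet, we see that $A$
separates an even number of its boundary lines, and none only if $A$ contains or misses
its limit set.

The separated inner lines form a finite forest in $\cB$. If it is nonempty, it has at
least three leaves, and all its leaves are sheets. Each of these has a separated outer
line, so $c(A)\ge3$. If it is empty, then $c(A)$ is even and no $\del K_v$ is divided.
In this case $c(A)\ne0$. For otherwise, since $\cB$ is connected, $A$ would contain or
miss the union of the limit sets of all the sheets, which is dense.

Thus $\lambda=2$, and arcs give minimum cuts. If $c(A)=2$, the two separated outer
lines bound the same sheet. The symmetric difference of $A$ with the cut of the arc
joining them has weight zero, so it is empty or all of $\del K$.
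\qed

\bold{Proof of Theorem \ref{thm:lower}.}
An isomorphism $\Lambda\to\Lambda'$ gives a permutation of the $x_i$ that carries one
list of conjugacy classes to a rearrangement of the other. Any rearrangement of the
holes is induced by an orientation--preserving homeomorphism of $\Sigma$. So there is a
homotopy equivalence $Y\to Y'$ matching the oriented outer circles, and the two words
are equivalent.

Conversely, suppose $\phi(w(\Lambda))=w(\Lambda')$. By Lemma \ref{lem:model} and Theorem
\ref{thm:canon}, after a conjugation $\phi$ preserves $F_m$, and it carries the
conjugacy classes of the $r_j$ to those of the $r'_j$, with multiplicity. No inversions
occur, because the outer circle keeps its orientation. So the induced automorphism of
$H_1(F_m)=\zed^m$ preserves the set of vectors $e_i$ and $e_i+e_j$, $i<j$. The $e_i$ are
the members of this set that are not sums of two others, so they are permuted. The
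vectors of multiplicity two are the edges, so this permutation is an isomorphism
$\Lambda\to\Lambda'$.
\qed

\appendix

\section{Appendix: Finding the minimum cuts}
\label{sec:app}

In this section we show that the constructions of \S\ref{sec:cuts} are efficient.

\begin{theorem}
\label{thm:alg}
Given a diagram with $n\ge2$ and $\lambda>0$, one can find in polynomial time a full
splitting with no simple bunch, and from it the splitting $S_0$ or the surface model of
Theorem \ref{thm:dich}, with the words of its boundary circles.
\end{theorem}

The only step that involves a search is the following one.

\begin{lemma}
\label{lem:search}
Given a full splitting, one can find a simple bunch in polynomial time, or determine
that there is none.
\end{lemma}

\bold{Proof.}
Find a tight placement and form the diagrams $\Gamma_v$. We use the description of
bunches in Lemma \ref{lem:cut}. If $K_v$ is trivial then $\Gamma_v$ is finite, and we
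test whether some two terminals can be separated from two others by $\lambda$ edges.

Otherwise, choose a tight placement $p$ of $\Gamma_v$ in a Cayley tree for $K_v$. Given
distinct terminals $f$ and $f'$, consider the finite sets that contain both and have
$d=\lambda$. By (\ref{eq:sub}) they are closed under intersection. Let $U(f,f')$ be the
smallest, if there is one. By Lemma \ref{lem:window} it lies over the segment
$[p(f),p(f')]$, so it can be found by flow computations in the corresponding window.

If $f$ and $f'$ belong to a simple bunch, then the terminals of $U=U(f,f')$ also form
one. So it suffices to list, for one $f$ in each orbit, polynomially many candidates for
$f'$, at polynomial distance from $f$.

By minimality, $U$ is connected. For $1\ne k\in K_v$, the sets $U$ and $kU$ share no
terminal, so $U-kU$ and $kU-U$ both have $d\ge\lambda$. Applying (\ref{eq:sub}) to $U$
and the complement of $kU$ gives $d(U-kU)=\lambda$. Hence $U\cap kU=\emptyset$, by
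minimality. Thus the distance from $f$ to $f'$ in $\Gamma_v$ is less than the number of
vertices of $\Gbar_v$.

If the component of $f$ is finite, there are polynomially many vertices this close to
$f$. The same is true if it is cyclic, with stabilizer $\langle h\rangle$. Indeed, each
such vertex is $h^jy$, with $y$ in a lift of a spanning tree through $f$, and $|j|$ is
polynomially bounded because $h$ translates the Cayley tree by at least one.

Suppose the component is nonabelian. By (\ref{eq:absorb}), an optimal set containing
$f$ or $f'$ stays optimal when $U$ is added to it. So $f$ and $f'$ reach the same
half--trees, and have the same center. As $K_v$ acts freely on its Cayley tree, this
leaves at most one candidate in each orbit, and Theorem \ref{thm:segment} finds it.
\qed

\bold{Proof of Theorem \ref{thm:alg}.}
Start with the full splitting given by Theorem \ref{thm:min}(b), and apply Lemma
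\ref{lem:search}. The terminals of a simple bunch lie in distinct orbits, so we can
change the presentation of $\Gamma_v$ to place them at one vertex. We then reassemble
and pull them off along a new edge.

To prevent growth from one round to the next, cut along the new splitting using a tight
placement, give each $\Gamma_v$ a minimal presentation, and reassemble. By Lemma
\ref{lem:cut} and Theorem \ref{thm:min}(a), the length is then $O(n\mu)$. After at most
$3n-3$ rounds no simple bunch remains.

By Lemma \ref{lem:rows}, a branch $P$ lies in a row exactly when its component in
$\Gamma_v$ is cyclic, with stabilizer $\langle k\rangle$, and $c(P\cup kP)=\lambda$. By
Lemma \ref{lem:band}, the crossed edges and the gluings of the bands are determined by
the weights $c(P\cup P')$ for neighbors $P$ and $P'$. Each of these weights can be
computed in a window of polynomial size, by Theorem \ref{thm:tight} and Lemma
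\ref{lem:window}. This gives $S_0$ or $\Sigma$. The inner circles carry the words $k$.
The word of an outer circle is found by following it along the bands, inserting
$k^{\pm1}$ each time it runs along a strip.
\qed

\end{document}
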